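\documentclass[12pt,leqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\IC}{{\mathbb C}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\IF}{{\mathbb F}}
\newcommand{\IH}{{\mathbb H}}
\newcommand{\ka}{{\mathcal A}}
\newcommand{\ki}{{\mathcal I}}
\newcommand{\kl}{{\mathcal L}}
\newcommand{\kp}{{\mathcal P}}
\newcommand{\emax}{e^{\max}_{w_0}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ins}{ins}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\NF}{NF}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
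\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Bases for symplectic character varieties via galleries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The regular functions on the ${\rm SL}_2$-character variety of a surface have a basis indexed by simple multicurves, and the mapping class group permutes this basis. Bases with this symmetry are known for groups of rank two, from webs, and for punctured surfaces, from cluster varieties. For closed surfaces and groups of higher rank their existence has been an open problem.

We solve this problem for all the groups $\Sp_{2n}$. The basis consists of the products of traces along those multicurves that have no $n+1$ pairwise crossing strands in the universal cover. We count these multicurves with root operators on galleries, which also appear in Ehrig's construction of MV-polytopes, and then reach closed surfaces through their coverings.
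\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Our goal is a basis of the regular functions on the $\Sp_{2n}$-character variety of a closed surface that is permuted by the mapping class group. For ${\rm SL}_2=\Sp_2$ the simple multicurves give such a basis, see \cite{Bul}, \cite{PrzSik} and \cite{ChaMar}. In rank two one has Kuperberg's webs \cite{Kup}, which Sikora and Westbury carried over to surfaces \cite{SikWes}. For arbitrary groups, Fock and Goncharov \cite{FocGon} proposed bases indexed by higher laminations, and Le \cite{Le} related these laminations to affine buildings. The resulting constructions of bases, \cite{GHKK} and \cite{GonShe}, need ideal triangulations and hence punctures. For a closed surface of genus at least two and a simple group of rank at least three we know of no earlier basis with this symmetry.

Our basis extends to surfaces the basis of symplectic tensor invariants given by chord diagrams without $n+1$ pairwise crossing chords, see \cite{Sun}, \cite{JonWel} and \cite{RubWes}. To count its elements we use root operators, which also appear in work of Ehrig \cite{Ehr}. An LS-gallery \cite{GauLit} describes an MV-cycle as seen from one chamber at infinity of the affine building. Ehrig showed that the views from the other chambers are obtained by applying root operators as often as possible, and that the weights of the resulting galleries determine the cycle. We apply these operators to all sections of a closed gallery. This removes the dependence on a base point and lets us glue the data of adjacent polygons. Only the combinatorics of the operators is needed.

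Traces and their relations are recalled in Section \ref{s_traces}, and laminations are defined in Section \ref{s_curves}. Section \ref{s_gall} contains the count and the gluing. In Section \ref{s_cliques} we show how to rewrite a multicurve that has too many crossing strands.

The main theorem is proved in Section \ref{s_results}. Give the surface a hyperbolic metric. A component of a multicurve is then homotopic to the $k$-fold traversal of a primitive closed geodesic, and we give each lift of this geodesic to $\IH^2$ the weight $k$. If several components lie on the same geodesic, we take the largest $k$. The multicurve is an \emph{$n$-lamination} if every set of pairwise crossing lifts has total weight at most $n$.

\begin{theorem}\label{main}
Let $S$ be a compact connected oriented surface of negative Euler characteristic, with or without boundary, and let $n\geq1$. The functions
$$\rho\longmapsto\prod_{g\text{ component of }\lambda}\tr\rho(g),\qquad\lambda\text{ an $n$-lamination on }S,$$
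form a basis of $\IC[\Hom(\pi_1S,\Sp_{2n})]^{\Sp_{2n}}$. The mapping class group permutes this basis.
\end{theorem}

For surfaces with boundary we compare the rewriting with the count. If $S$ is closed and of large genus, any two rewritings can be compared on a non-compact covering. The remaining genera follow by passing to a covering of large prime degree $p$ and calculating modulo $p$. We claim no positivity for the basis, and we do not treat the other simple groups.

\section{Fuchsian groups and traces}\label{s_traces}
We first set up the groups, the trace functions and the relations among them.

\subsection*{Notations for the groups}
Fix $n\geq1$, let $G=\Sp_{2n}(\IC)$ and $V=\IC^{2n}$. The irreducible representations $V_\nu$ of $G$ are self-dual and are indexed by the partitions $\nu$ with at most $n$ rows.

By $\Gamma$ we denote a non-trivial, torsion-free, convex cocompact subgroup of ${\rm PSL}_2(\IR)$. The groups $\pi_1S$ of Theorem \ref{main} are of this kind. An \emph{axis} is the axis of a non-trivial element of $\Gamma$. Distinct axes have no common endpoint. Two geodesics \emph{cross} if they meet transversally.

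Either $\Gamma$ is cocompact, or it is free. In the second case it has a fundamental domain $D\subset\IH^2$ bounded by $2d$ geodesics with disjoint closures, which are paired by a basis of $\Gamma$. We call the translates of $D$ \emph{tiles} and their boundary geodesics \emph{sides}. The graph dual to the tiling is a tree. The limit set is nowhere dense in the circle and contains no endpoint of a side.

\subsection*{Trace functions}
A \emph{curve} $[g]$ is an element $g\neq1$ of $\Gamma$ up to conjugation and inversion. Let $\kp(\Gamma)$ be the polynomial ring over $\IQ$ on the set of curves. Its monomials are the \emph{multicurves}, and their factors are the \emph{components}. We put $[1]=-2n$.

Let $\ka(\Gamma)$ be the ring of $G$-invariant regular functions on the variety $\Hom(\Gamma,G)$. We define a ring homomorphism
$$\kp(\Gamma)\to\ka(\Gamma),\quad\gamma\mapsto t_\gamma,\qquad t_{[g]}(\rho)=-\tr\rho(g).$$

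Suppose that $\Gamma$ is free. Write $|\gamma|$ for the total length of the cyclically reduced words of the components of $\gamma$. Let $\ka_N$ be the space of invariants of degree at most $N$ in the matrix entries on $G^d$. By the first fundamental theorem \cite{Pro}, $\ka_N$ is spanned by the $t_\gamma$ with $|\gamma|\leq N$, and the equivariant maps $G^d\to\End V$ are spanned by the maps $\rho\mapsto t_\gamma(\rho)\rho(g)$. By the Peter--Weyl theorem,
\begin{equation}\label{PW}
\dim\ka_N=\sum_{|\nu_1|+\dots+|\nu_d|\leq N}\dim\big(V_{\nu_1}^{\otimes2}\otimes\dots\otimes V_{\nu_d}^{\otimes2}\big)^G.
\end{equation}

\begin{definition}
Take a graph with one vertex and $r$ oriented loops labelled $g_1,\dots,g_r\in\Gamma$. We call it a \emph{rose} with $r$ \emph{petals}. A perfect matching $m$ of its $2r$ half-edges joins the petals into closed paths. Let $\gamma_m\in\kp(\Gamma)$ be the product of the classes of these paths, and put
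$$P(g_1,\dots,g_r)=\sum_m\gamma_m.$$
A \emph{relation} is the product of a multicurve and an element $P(g_1,\dots,g_r)$ with $r>n$. The relations span an ideal $\ki(\Gamma)$.
\end{definition}

Sorting the matchings by the partner of one half-edge expresses $P(g_1,\dots,g_r)$ through roses with $r-1$ petals. So $\ki(\Gamma)$ is spanned by the relations with $r=n+1$. The following Pfaffian identity is classical \cite{Pro}.

\begin{lemma}\label{pfaffian}
The trace function of a relation vanishes on $\Hom(\Gamma,\Sp_{2n}(K))$ for every field $K$.
\end{lemma}
\begin{proof}
This is an identity with integer coefficients on $\Sp_{2n}^r$, so we may take $K=\IC$. Put $x_i=\rho(g_i)+\rho(g_i)^{-1}$. Every closed path has two orientations, so the value of $P(g_1,\dots,g_r)$ at $\rho$ is
$$\sum_{\sigma\in S_r}\ \prod_{(i_1\dots i_k)\text{ cycle of }\sigma}\Big(-\frac12\tr x_{i_1}\cdots x_{i_k}\Big).$$
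The matrix $x=\sum u_ix_i$ is self-adjoint for the symplectic form. Its eigenvalues are therefore $n$ numbers, each taken twice. Up to sign, the sum above is the coefficient of $u_1\cdots u_r$ in the $r$-th elementary symmetric function of these $n$ numbers. This is zero for $r>n$.
\end{proof}

\section{Multicurves and laminations}\label{s_curves}
We define the index set of the basis and the order used in all inductions.

\subsection*{Laminations}
Write a curve as $[c^k]$ with $c$ primitive and $k\geq1$. We call $k$ its \emph{exponent}, and the axes of the conjugates of $c$ its \emph{lines}. For a multicurve $\gamma$ and an axis $\ell$, the exponents of the components that have $\ell$ as a line form a partition $\kappa_\gamma(\ell)$. These partitions determine $\gamma$. Let $k_\gamma(\ell)$ be the largest part of $\kappa_\gamma(\ell)$. The lines of $\gamma$ form a locally finite family.

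\begin{definition}
A \emph{clique} of $\gamma$ is a finite set $C$ of pairwise crossing lines of $\gamma$. Its \emph{weight} is $\sum_{\ell\in C}k_\gamma(\ell)$. Let $\omega(\gamma)$ be the supremum of the weights of all cliques. The set of \emph{$n$-laminations} is
$$\kl_n(\Gamma)=\{\gamma\mid\omega(\gamma)\leq n\}.$$
\end{definition}

\begin{remark}\label{topological}
Crossing depends only on the cyclic order of endpoints. So $\kl_n(\pi_1S)$ does not depend on the metric and is preserved by the homeomorphisms of $S$. The $1$-laminations are the simple multicurves. If all components are primitive, then $\omega(\gamma)$ is the dimension of Sageev's cube complex dual to $\gamma$ \cite{Sag}.
\end{remark}

An inclusion $H\subset\Gamma$ of such groups induces a ring homomorphism $\iota:\kp(H)\to\kp(\Gamma)$. It maps curves to curves and relations to relations. Exponents can only grow under $\iota$, so
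\begin{equation}\label{omega}
\omega(\iota(\beta)\epsilon)\geq\omega(\beta)
\end{equation}
for all multicurves $\beta$ of $H$ and $\epsilon$ of $\Gamma$.

\subsection*{Intersection numbers}
A \emph{test geodesic} $\mu$ is an axis, or a geodesic with both endpoints outside the limit set. We put
$$i(\gamma,\mu)=\sum_\ell|\kappa_\gamma(\ell)|,$$
where $\ell$ runs over the lines crossing $\mu$, modulo the stabiliser of $\mu$. This number is finite and additive over the components. Equivalently, $i([g],\mu)$ counts the $\langle g\rangle$-orbits of translates of $\mu$ that cross the axis of $g$.

\begin{definition}
We write $\gamma'<\gamma$ if $i(\gamma',\mu)\leq i(\gamma,\mu)$ for all test geodesics $\mu$, and if in addition one of these inequalities is strict or $\gamma'$ has more components than $\gamma$.
\end{definition}

This is a strict partial order, and it is compatible with multiplication.

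\begin{lemma}\label{order}
\begin{enumerate}
\item Given $\gamma$, only finitely many $\gamma'$ satisfy $i(\gamma',\cdot)\leq i(\gamma,\cdot)$.
\item Let $\Gamma$ be free. Then $\gamma'<\gamma$ implies $|\gamma'|\leq|\gamma|$, and the function $i(\gamma,\cdot)$ determines all the numbers $|\kappa_\gamma(\ell)|$.
\item Let $\Gamma$ be cocompact and let $H\subset\Gamma$ be free of finite rank. Then $\beta'<\beta$ implies $\iota(\beta')<\iota(\beta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\Gamma$ is free, then $2|\gamma|$ is the sum of the $i(\gamma,\mu)$ over the sides $\mu$ of $D$. If $\Gamma$ is cocompact, the intersection number with a filling curve bounds the hyperbolic length. This proves (i) and the first part of (ii).

For the second part, cut the circle into consecutive arcs $I,K,J,K'$ at points outside the limit set. Let $i(X)$ be the intersection number of $\gamma$ with the geodesic that spans the arc $X$. Then
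$$i(I\cup K)+i(K\cup J)-i(K)-i(K')=2\sum_{\ell\text{ joins $I$ to $J$}}|\kappa_\gamma(\ell)|.$$
Now let $I$ and $J$ shrink to the endpoints of a given axis.

In (iii), every axis of $\Gamma$ is a test geodesic for $H$. Indeed, suppose that the attracting fixed point of $g\in\Gamma$ is a limit point of $H$. Then the points $g^jx$, $j\geq0$, project to a compact discrete subset of $H\backslash\IH^2$, so $H$ contains a positive power of $g$. The second description of $i$ shows that $i(\iota(\beta),\mu)$ is the sum of the $i(\beta,\mu')$ over the $H$-orbits of $\Gamma$-translates $\mu'$ of $\mu$. So the inequalities are preserved. A strict inequality is always attained at an axis of $\Gamma$, because these axes are dense and $i(\beta,\mu)$ is locally constant while the endpoints of $\mu$ avoid the limit set of $H$. Finally, $\iota$ preserves the number of components.
\end{proof}

\section{Galleries}\label{s_gall}
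This section takes place in a disc. We count certain classes of chord diagrams by galleries and show that these classes can be glued.

\subsection*{Root operators}
A \emph{gallery} is a sequence $\delta=(0=\delta_0,\delta_1,\dots,\delta_N)$ in $\IZ^n$ whose steps are weights $\pm\varepsilon_i$ of $V$. It is thus an edge path in the apartment of the dual group ${\rm SO}_{2n+1}$. Its weight is $\wt(\delta)=\delta_N$. It is \emph{closed} if $\delta_N=0$, and \emph{dominant} if all $\delta_j$ are partitions. The \emph{section} $\delta[i,j]$ is the gallery formed by the steps $i+1,\dots,j$.

Let $\alpha$ be a simple root of $G$. If the minimum of the $\langle\delta_j,\alpha^\vee\rangle$ is negative, the root operator $e_\alpha$ reflects the step at which this minimum is first reached. We use two results of Littelmann \cite{Lit}.
\begin{enumerate}
\item Applying root operators to $\delta$ for as long as possible leads to a unique dominant gallery. As in \cite{Ehr} we denote it by $\emax(\delta)$.
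\item Let $\tau_1,\dots,\tau_k$ be dominant galleries of weights $\nu_1,\dots,\nu_k$. The number of closed dominant concatenations $\delta^1*\dots*\delta^k$ with $\emax(\delta^i)=\tau_i$ for all $i$ is $\dim(V_{\nu_1}\otimes\dots\otimes V_{\nu_k})^G$.
\end{enumerate}
On each section, $e_\alpha$ acts as $e_\alpha$ or as the identity. Hence applying root operators to $\delta$ does not change $\emax(\delta[i,j])$.

\subsection*{Chord diagrams}
For a word $u$ in distinct letters, let $\ins(u)$ and $\rec(u)$ be the \emph{transposes} of its Robinson--Schensted insertion and recording tableaux. Their common shape is the \emph{shape} of $u$. Its first column is as long as the longest increasing subword. For the standard properties of this correspondence see \cite[Ch.~7]{Sta}.

A \emph{chord diagram} $M$ is a perfect matching of points $1,\dots,N$, placed counterclockwise on a circle. Its \emph{crossing number} is the largest number of pairwise crossing chords. For $0\leq i\leq j\leq N$, list the partners of $i+1,\dots,j$ and omit those that lie in this interval. Order the remaining letters counterclockwise, starting after $j$. We call the result the \emph{word} of the interval and denote its shape by $\nu_M(i,j)$. Increasing subwords correspond to pairwise crossing chords.

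\begin{theorem}\label{sundaram}
\begin{enumerate}
\item \textbf{(\cite{Sun}, \cite{CDDSY})} The map $M\mapsto\delta_M=(\nu_M(0,j))_{0\leq j\leq N}$ is a bijection from the chord diagrams of crossing number at most $n$ to the closed dominant galleries with $N$ steps.
\item \textbf{(\cite{PRW})} This bijection turns rotation into promotion. That is, if $M'$ arises from $M$ by lowering all labels by one modulo $N$, then $\delta_{M'}[0,N-1]=\emax(\delta_M[1,N])$.
\end{enumerate}
\end{theorem}

So the root operators recover the view from every other base point. This is our counterpart of the formula for the vertices of an MV-polytope in \cite{Ehr}.

\begin{corollary}\label{sections}
If $M$ has crossing number at most $n$, then
$$\nu_M(i,j)=\wt\big(\emax(\delta_M[i,j])\big)\quad\text{for all }0\leq i\leq j\leq N.$$
\end{corollary}
\begin{proof}
For $i=0$ this is the definition. For $i>0$, neither side changes when $(M,i,j)$ is replaced by $(M',i-1,j-1)$.
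\end{proof}

\subsection*{Blocks and moves}
A \emph{block diagram} is a chord diagram whose points are divided into labelled, possibly empty intervals, the \emph{blocks}, such that no chord has both ends in one block. The shape and the recording tableau of a block are those of its word.

Take three consecutive points of a block. If their letters are not monotone, the smallest and the largest letter are adjacent, and we exchange the two corresponding chord ends. If the letters are monotone, we do nothing. This involution is called a \emph{move}. On the word of the block it is a Knuth move. A \emph{class} is an equivalence class of block diagrams under moves.

The third letter lies between the two exchanged letters. This has the following consequence.
\begin{itemize}
\item[$(*)$] If the two exchanged chords end in an interval disjoint from the block, then so does the third chord.
\end{itemize}

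\begin{lemma}\label{moves}
\begin{enumerate}
\item A move preserves the recording tableaux of the other blocks. Moves in different blocks commute.
\item A class contains exactly one diagram for each choice of recording tableaux that have the shapes of its blocks.
\item The crossing number is constant on a class. So is the shape of the permutation formed by the chords between two given blocks.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By $(*)$, the standardised word of another block is unchanged or undergoes a dual Knuth move. This preserves its recording tableau. Now take two triples in different blocks. Unless they are joined by three chords, $(*)$ shows that neither move changes the relative order of the letters of the other triple, so the moves commute. If they are joined by three chords, these form a permutation in $S_3$. One move then changes only its recording tableau and the other only its insertion tableau.

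(ii) Knuth moves connect exactly the words with a given insertion tableau. With (i) this gives existence. For uniqueness, take a sequence of moves that preserves all recording tableaux, and sort it by blocks using (i). The moves in each block then preserve both tableaux of its word, so together they do nothing.

(iii) The second claim follows from $(*)$. For the first, note that a move changes only whether the two exchanged chords $x,z$ cross. Suppose that they cross after the move and belong to a set $C$ of pairwise crossing chords. The third chord $y$ crosses exactly one of them, say $x$, so $y\notin C$. Every other chord of $C$ separates the two adjacent ends of $x,z$ from their two far ends, and hence crosses $y$. So $(C\setminus\{z\})\cup\{y\}$ was pairwise crossing before the move. Thus no move raises the crossing number, and moves are involutions.
\end{proof}

\begin{proposition}\label{count}
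There are at most $\dim(V_{\nu_1}\otimes\dots\otimes V_{\nu_k})^G$ classes of crossing number at most $n$ whose blocks have the shapes $\nu_1,\dots,\nu_k$.
\end{proposition}
\begin{proof}
Fix a standard tableau $\tau_i$ of each shape $\nu_i$ and read it as a dominant gallery. Every class contains a diagram $M$ with these recording tableaux. By Corollary \ref{sections}, $\emax$ sends the section of $\delta_M$ that belongs to the $i$-th block to $\tau_i$. The claim follows from Theorem \ref{sundaram}(i) and Littelmann's count.
\end{proof}

Divide the blocks of $M$ into two cyclically consecutive groups $X$ and $Y$. Let $M^X$ arise from $M$ by deleting the chords with both ends in $Y$ and merging $Y$ into one block. Define $M^Y$ in the same way.

\begin{proposition}\label{glue}
The classes of $M^X$ and $M^Y$ determine the class of $M$.
\end{proposition}
\begin{proof}
A move of $M$ in a block of $X$ induces a move of $M^X$. By $(*)$ it induces a move of $M^Y$ or leaves $M^Y$ unchanged. The same holds with $X$ and $Y$ interchanged.

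Let $L$ be a diagram such that $L^X$ and $L^Y$ are equivalent to $M^X$ and $M^Y$. The blocks of $L$ and $M$ have the same shapes. After applying moves to $M$, we may assume that they have the same recording tableaux. Let $\sigma$ and $\sigma'$ be the standardised words of the merged blocks of $M^X$ and $L^X$. By Lemma \ref{moves}(i) and (ii), moves in the merged block alone carry $M^X$ to $L^X$. Hence $\ins(\sigma)=\ins(\sigma')$.

The merged blocks of $M^Y$ and $L^Y$ have the inverse words, so the same argument gives $\rec(\sigma)=\rec(\sigma')$. Therefore $\sigma=\sigma'$. Lemma \ref{moves}(ii) now gives $M^X=L^X$ and $M^Y=L^Y$, and so $M=L$.
\end{proof}

\section{Cliques}\label{s_cliques}
Here $\Gamma$ is free and $\gamma$ is a multicurve with $\omega=\omega(\gamma)>n$. We look for a relation whose largest term is $\gamma$. It will be placed at a clique. The clique has to be chosen with care, because it may share lines with its own translates.

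We write $k=k_\gamma$. Until Proposition \ref{reduction} we assume that $k(\ell)\leq n$ for all $\ell$. Every clique of weight $\omega$ then has at least two lines.

\subsection*{Good cliques}
The lines of a clique give pairwise intersecting paths in the dual tree, so they all meet a common tile. Only finitely many lines meet a tile. Hence there are finitely many $\Gamma$-orbits of cliques, and $\omega$ is finite.

The endpoints of a geodesic $e$ cut the circle into two arcs, both of which we order counterclockwise. A line $s$ crossing $e$ has an endpoint $a(s)$ in the first arc and an endpoint $b(s)$ in the second. We write $s<_es'$ if $a(s)<a(s')$ and $b(s)<b(s')$. Two distinct lines crossing $e$ cross each other exactly when they are comparable.

\begin{definition}
In the disc model, the endpoints of a clique $C$ of weight $\omega$ span a convex Euclidean polygon. Put
$$\Theta(C)=\frac{\text{product of the side lengths of this polygon}}{\prod_{s\in C}|s|^2},$$
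where $|s|$ is the Euclidean distance between the endpoints of $s$. We call $C$ \emph{good} if $\Theta(C)$ is maximal among the cliques of weight $\omega$. A \emph{corner} of $C$ is an ordered pair $(s,s')$ of its lines such that an endpoint of $s'$ directly follows an endpoint of $s$, counterclockwise on the polygon.
\end{definition}

Each endpoint occurs twice in the numerator and twice in the denominator. So $\Theta$ is invariant under M\"obius transformations, and good cliques exist.

The next two lemmas are exchange arguments like those for shortest curves in \cite{FHS}. We break ties with an invariant order, a device used in \cite{Min}. The group $\Gamma$ is left-orderable and acts freely on the ordered pairs of crossing lines. So these pairs carry a $\Gamma$-invariant total order. Of two finite sets of pairs, call that one larger which contains the largest element of their symmetric difference. From now on, \emph{$C$ is the clique with the largest set of corners among the good cliques all of whose lines meet $D$.} The stabiliser of $C$ is trivial, since it permutes finitely many crossing points.

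\begin{lemma}\label{interval}
For $g\neq1$, the common lines of $C$ and $gC$ can be listed as $u_1,\dots,u_q$ so that each $(u_j,u_{j+1})$ is a corner of both cliques.
\end{lemma}
\begin{proof}
Let $e$ be the side of $D$ facing $gD$, and let $e'$ be the side of $gD$ facing $D$. The common lines cross both sides, and $<_e$ and $<_{e'}$ agree on them. List them in this order. Call a line $s$ \emph{inner} if $u_j<_es<_eu_{j+1}$. Inner lines cross both $e$ and $e'$. We have to show that neither clique has one.

The endpoints of $u_j$ and $u_{j+1}$ cut the circle into four arcs. The inner lines join two opposite arcs, and the remaining lines of either clique join the other two. So exchanging the inner lines of $C$ with those of $gC$ produces two cliques $C_1$ and $C_2$. The sum of the weights and the product of the values of $\Theta$ do not change, so both are good. All lines of $C_1$ meet $D$, and all lines of $C_2$ meet $gD$.

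No inner line is common to $C$ and $gC$. If an inner line exists, the two exchanged sets of corners therefore differ. The largest element of their symmetric difference makes $C_1$ larger than $C$, or $C_2$ larger than $gC$. Both contradict the choice of $C$.
\end{proof}

Let $t$ be an oriented line, and let $C'$ be a clique of weight $\omega$ containing $t$. List the other lines of $C'$ in the order $<_t$, repeating each line $s$ exactly $k(s)$ times. This gives a sequence $s_1(C'),\dots,s_r(C')$ with $r=\omega-k(t)$. Say that $s$ is \emph{before} $s'$ if the two lines are disjoint and $t$ crosses $s$ first. We write $C'\leq C''$ if every $s_i(C')$ is equal to or before $s_i(C'')$. This is a partial order.

\begin{lemma}\label{total}
The translates of $C$ that contain $t$ are totally ordered.
\end{lemma}
\begin{proof}
Let $(s_i)$ and $(s_i')$ be the sequences of two distinct translates. If $s_i<_ts_i'$, then $t,s_1,\dots,s_i,s_i',\dots,s_r'$ form a clique of weight greater than $\omega$. By symmetry, $s_i$ and $s_i'$ are equal or disjoint. By Lemma \ref{interval}, the indices $i$ with $s_i\neq s_i'$ form an interval. So it is enough to exclude that two adjacent indices give opposite orders.

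Suppose that $i$ and $i+1$ do, and write $a_i=a(s_i)$ and so on. After interchanging the cliques if necessary, we have
$$a_i<a_i'\leq a_{i+1}'<a_{i+1},\qquad b_i'<b_i\leq b_{i+1}<b_{i+1}'.$$
In particular $s_i\neq s_{i+1}$ and $s_i'\neq s_{i+1}'$, so all these inequalities are strict. Exchanging the two sequences after the index $i$ gives two cliques of weight $\omega$. In the product of their values of $\Theta$, the factor $|a_i-a_{i+1}|\,|a_i'-a_{i+1}'|$ is replaced by $|a_i-a_{i+1}'|\,|a_i'-a_{i+1}|$. This is larger by Ptolemy's theorem. The same holds for the points $b$, and nothing else changes. This contradicts the maximality of $\Theta(C)$.
\end{proof}

Let $c$ generate the stabiliser of $t$ and translate in the direction of $t$. Then $c$ acts on this ordered set with finitely many orbits and moves all crossing points forward by a fixed distance. So the set, if it is not empty, is ordered like $\IZ$.

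\subsection*{The rewriting step}
\begin{proposition}\label{reduction}
Let $\Gamma$ be free and $\omega=\omega(\gamma)>n$. There is a relation of the form
$$a\gamma+\sum_{\gamma'<\gamma}a_{\gamma'}\gamma'$$
with integer coefficients and $1\leq a\leq(2\omega-1)!!$.
\end{proposition}
\begin{proof}
Suppose first that $\gamma$ has a component $[c^k]$ with $k>n$. The terms of $P(c,\dots,c)$, with $k$ entries, are products of classes $[c^{j_i}]$ with $\sum|j_i|\leq k$. Each term is $[c^k]$ or a multiple of a smaller multicurve, and $[c^k]$ does occur. We multiply by the other components of $\gamma$.

Otherwise choose $C$ as above. Let $\widetilde R$ be the graph whose vertices are the translates of $C$ and which has, for every line $t$, exactly $k(t)$ edges between any two consecutive vertices containing $t$. The group $\Gamma$ acts freely on $\widetilde R$, and the quotient is a rose with $\omega$ petals. Consider its element $P=\sum_m\gamma_m$.

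Let $\gamma_0$ be the product of the curves $[c^{k(t)}]$, one for each orbit of lines $t$ that meets $C$, where $c$ generates the stabiliser of $t$. It divides $\gamma$. It is one of the terms $\gamma_m$, obtained by following each line and joining the parallel edges cyclically. It suffices to show that every $\gamma_m$ is equal to $\gamma_0$ or is a multiple of a smaller multicurve.

Let $\mu$ be a test geodesic, and let $U$ be one of the open half-planes it bounds. Call a vertex \emph{inside} if one of its lines lies in $U$. Call an edge \emph{cut} if exactly one of its ends is inside.

If the axis of $h\in\Gamma$ crosses $\mu$, then every $h$-invariant path contains a cut edge. Indeed, each vertex has a line different from the axis of $h$. High powers of $h^{\pm1}$ move this line into either half-plane. A clique with a line in the opposite half-plane is not inside.

Now we count the cut edges along a line $t$. If $t\subset U$, all vertices containing $t$ are inside. If $t$ is disjoint from $U$, none is. Let $t$ cross $\mu$, and orient it to leave $U$. A line before a line contained in $U$ is itself contained in $U$. By Lemma \ref{total}, the inside vertices therefore form an initial segment, and exactly $k(t)$ edges along $t$ are cut. So modulo the stabiliser of $\mu$ there are exactly $i(\gamma_0,\mu)$ cut edges.

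A matching $m$ decomposes $\widetilde R$ into edge-disjoint paths. A component of $\gamma_m$ of exponent $j$ gives $j$ infinite paths for each of its lines. A factor $[1]$ gives closed paths. Every path whose line crosses $\mu$ uses a cut edge. Hence
$$i(\gamma_m,\mu)\leq i(\gamma_0,\mu),$$
where factors $[1]$ are ignored.

Suppose that equality holds for all $\mu$. Then no closed path contains a cut edge. But every edge is cut for some $\mu$. To see this, let it join $C'<C''$, with $s_i(C')$ before $s_i(C'')$. Take $\mu$ just beyond $s_i(C')$, with endpoints outside the limit set. Then $C'$ is inside. The vertex $C''$ is not, because all its lines meet $s_i(C'')$. So $\gamma_m$ has no factor $[1]$. By Lemma \ref{order}(ii), $\gamma_m$ arises from $\gamma_0$ by splitting the exponents into parts. Thus $\gamma_m=\gamma_0$, or $\gamma_m$ has more components.
\end{proof}

\begin{remark}
Let $n=2$ and let $\Gamma$ be free on $a,b$. Then
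$$P(a,a,b)=2[a^2b]+2[a^{-2}b]+2[a][ab]+2[a][a^{-1}b]+[a^2][b]+[a]^2[b].$$
On the one-holed torus, the only term that is not a $2$-lamination is $[a^2][b]$. On the pair of pants with boundary curves $a$, $b$ and $a^{-1}b$, it is $[a^2b]$.
\end{remark}

\section{Coverings and Results}\label{s_results}
We prove the main theorem for free groups, then for closed surfaces of large genus, and then in general.

\subsection*{Free groups}
\begin{theorem}\label{free}
Let $\Gamma$ be free. Then $\kl_n(\Gamma)$ is a basis of $\kp(\Gamma)/\ki(\Gamma)$, and the $t_\lambda$ with $\lambda\in\kl_n(\Gamma)$ form a basis of $\ka(\Gamma)$. The expansion of a multicurve $\gamma$ involves only laminations $\lambda\leq\gamma$.
\end{theorem}
\begin{proof}
By Proposition \ref{reduction} and Lemma \ref{order}, every $\gamma$ is congruent modulo $\ki(\Gamma)$ to a combination of $n$-laminations $\lambda\leq\gamma$. In particular, the $t_\lambda$ with $|\lambda|\leq N$ span $\ka_N$. It remains to show that there are at most $\dim\ka_N$ such $\lambda$.

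Orient all axes $\Gamma$-invariantly. Replace each line $\ell$ of $\lambda$ by parallel narrow bundles of chords, whose sizes from left to right are the parts of $\kappa_\lambda(\ell)$. Two of these chords are to cross exactly when they lie in the same bundle. For a finite connected union $A$ of tiles, the lines meeting $A$ give a block diagram $M_A(\lambda)$. It has one block for each boundary side of $A$, consisting of the endpoints beyond that side. Its crossing number is at most $n$.

The two tiles at a side give mutually inverse words for this side. So paired sides of $D$ have blocks of the same shape. The sizes of these $d$ shapes add up to $|\lambda|$. By Proposition \ref{count} and \eqref{PW}, the diagrams $M_D(\lambda)$ with $|\lambda|\leq N$ fall into at most $\dim\ka_N$ classes.

Suppose that $M_D(\lambda)$ and $M_D(\lambda')$ lie in the same class. By invariance, the same holds for every tile. Adding one tile at a time and using Proposition \ref{glue}, we see that it holds for every $A$. Given an axis $\ell$, choose a chain $A$ of tiles along $\ell$ so long that no other line of $\lambda$ or $\lambda'$ crosses both of its end sides. In $M_A(\lambda)$, the chords between these two blocks form a permutation whose shape has the column lengths $\kappa_\lambda(\ell)$. Lemma \ref{moves}(iii) gives $\kappa_\lambda(\ell)=\kappa_{\lambda'}(\ell)$. Hence $\lambda=\lambda'$.
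\end{proof}

For a free group $H$ we write $\NF_H$ for the expansion in $n$-laminations.

\begin{corollary}\label{presentation}
For cocompact $\Gamma$ as well, the trace map $\IC\otimes\kp(\Gamma)/\ki(\Gamma)\to\ka(\Gamma)$ is an isomorphism.
\end{corollary}
\begin{proof}
Write $\Gamma$ as the quotient of a free group $F$ by the standard relator $w$. In genus at least two, the subscheme of $\Hom(F,G)$ defined by $\rho(w)=1$ is a complete intersection with rational singularities \cite{HSS}. In particular it is reduced. By the Reynolds operator, $\ka(F)\to\ka(\Gamma)$ is onto, and its kernel consists of the functions $\tr((\rho(w)-1)X(\rho))$ with $X$ equivariant. So the kernel is spanned by the trace functions of the elements $([wg]-[g])\gamma$. These elements map to zero in $\kp(\Gamma)$. The claim now follows from Theorem \ref{free}.
\end{proof}

\subsection*{Large genus}
The next proof has the form of the diamond lemma \cite{Ber}.

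\begin{proposition}\label{large}
Let $\Gamma$ be cocompact of genus $\mathsf g$ with $2\mathsf g>3n+3$. Then the conclusion of Proposition \ref{reduction} holds for $\Gamma$, and $\kl_n(\Gamma)$ is a basis of $\kp(\Gamma)/\ki(\Gamma)$.
\end{proposition}
\begin{proof}
A subgroup with at most $3n+3$ generators has infinite index, so it is free and convex cocompact. A \emph{lifting} of a multicurve $\gamma$ is a triple $(H,\beta,\epsilon)$, where $H\subset\Gamma$ is free of finite rank, $\beta\notin\kl_n(H)$ is a multicurve of $H$, and $\gamma=\iota(\beta)\epsilon$. It is \emph{small} if $H$ has at most $n+1$ generators and $\beta$ has at most $n+1$ components. We say that $(H_0,\beta_0,\epsilon_0)$ \emph{refines} $(H,\beta,\epsilon)$ if $H_0\subset H$, and $\beta=\iota(\beta_0)\beta'$ and $\epsilon_0=\iota(\beta')\epsilon$ for some multicurve $\beta'$ of $H$.

By \eqref{omega}, an $n$-lamination has no lifting. Every other $\gamma$ has a small one. Indeed, choose a clique of weight greater than $n$ with at most $n+1$ lines. For each orbit of lines that meets it, pick one such line $\ell$ of the clique, a generator $c$ of its stabiliser, and elements carrying $\ell$ to the other lines of the clique in this orbit. Let $H$ be generated by all these elements, and let $\beta$ be the product of the curves $[c^{k_\gamma(\ell)}]$. Applying Proposition \ref{reduction} to $\beta$ proves the first claim, by Lemma \ref{order}(iii) and \eqref{omega}. So $\kl_n(\Gamma)$ spans. The same construction inside a free subgroup shows that every lifting is refined by a small one.

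Any two small liftings $(H_1,\beta_1,\epsilon_1)$ and $(H_2,\beta_2,\epsilon_2)$ of $\gamma$ refine a common lifting. Number the components of $\gamma$, and identify those of $\beta_1$ and $\beta_2$ with sets of indices $J_1$ and $J_2$. For each index in $J_1\cap J_2$, choose an element of $\Gamma$ that conjugates a representative in $H_1$ to a representative in $H_2$. These elements, together with $H_1$ and $H_2$, generate a group $H$ with at most $3n+3$ generators. For $\beta$ we take the product of the resulting curves of $H$ over $J_1\cup J_2$.

We now define a linear map $\NF:\kp(\Gamma)\to\IQ\kl_n(\Gamma)$ that fixes all $n$-laminations and satisfies
\begin{equation}\label{NF}
\NF(\iota(\beta)\epsilon)=\NF\big(\iota(\NF_H\beta)\,\epsilon\big)
\end{equation}
for all free $H\subset\Gamma$ of finite rank and all multicurves $\beta$ and $\epsilon$. If $\beta\in\kl_n(H)$, this condition is empty. Suppose that $\NF$ is defined, and that \eqref{NF} holds, on all multicurves smaller than $\gamma\notin\kl_n(\Gamma)$. For every lifting of $\gamma$, the right side of \eqref{NF} is then defined, by Lemma \ref{order}(iii). We must show that it does not depend on the lifting.

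By the above, it suffices to compare $(H,\beta,\epsilon)$ with a refinement $(H_0,\beta_0,\epsilon_0)$. Write $\iota(\NF_{H_0}\beta_0)\beta'=\sum c_j\beta_j$ in $\kp(H)$. This element is congruent to $\beta$ modulo $\ki(H)$, and $\iota(\beta_j)\epsilon<\gamma$ for all $j$. By induction,
$$\sum_jc_j\NF(\iota(\beta_j)\epsilon)=\sum_jc_j\NF\big(\iota(\NF_H\beta_j)\epsilon\big)=\NF\big(\iota(\NF_H\beta)\epsilon\big).$$
The left side is the value given by the refinement. So $\NF$ is well defined.

The labels of a rose with $n+1$ petals lie in a free subgroup. By \eqref{NF}, the map $\NF$ therefore vanishes on $\ki(\Gamma)$. This proves linear independence.
\end{proof}

\subsection*{General case}
Let $\Gamma$ be any cocompact group and $S=\Gamma\backslash\IH^2$. Fix a surjection $\chi:\Gamma\to\IZ$. For a prime $p$, put $\Gamma_p=\chi^{-1}(p\IZ)$ and let $S_p\to S$ be the corresponding cyclic covering. We always take $p>n$, and so large that Proposition \ref{large} applies to $\Gamma_p$. We compare $S$ with $S_p$ in the manner of Smith theory, see \cite{Tre}.

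Let $\widetilde\gamma$ be the full preimage of a multicurve $\gamma$ in $S_p$. A component $[g]$ gives $p$ conjugates of $g$ if $g\in\Gamma_p$, and gives $[g^p]$ otherwise. If $p$ divides no exponent of $\gamma$, then $\kappa_{\widetilde\gamma}=\kappa_\gamma$. So $\lambda\mapsto\widetilde\lambda$ is a bijection from $\kl_n(\Gamma)$ to the set of elements of $\kl_n(\Gamma_p)$ fixed by the deck group.

\begin{lemma}\label{integral}
Let $R$ be a finite graph with a map to $S$. For all large $p$ the following holds. Let $\gamma$ be a multicurve of $\Gamma_p$ that runs over each edge of the preimage of $R$ at most once. Then $\NF(\gamma)$ has coefficients in $\IZ_{(p)}$, and $\gamma-\NF(\gamma)$ is a $\IZ_{(p)}$-linear combination of relations.
\end{lemma}
\begin{proof}
By the bound on $a$ in Proposition \ref{reduction}, it is enough to bound $\omega(\gamma')$ for all $\gamma'\leq\gamma$ independently of $p$.

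A hyperbolic triangle has inradius less than $1$. By Helly's theorem, applied to the convex $1$-neighbourhoods of the lines, all lines of a clique pass within distance $1$ of one point. So there is a compact set $B\subset\IH^2$ such that all lines of any given clique meet one $\Gamma$-translate of $B$.

The axes of the non-trivial normal subgroup $\ker\chi$ are dense among all geodesics. By compactness, there are such axes $\mu_1,\dots,\mu_q$ and open segments $\sigma_j\subset\mu_j$, shorter than all translation lengths in $\Gamma$, such that every geodesic meeting $B$ crosses some $\sigma_j$. Hence
$$\omega(\gamma')\leq q\max_{j,\ g\in\Gamma}i(\gamma',g\mu_j)\leq q\max_{j,\ g\in\Gamma}i(\gamma,g\mu_j).$$
The stabiliser of $g\mu_j$ in $\Gamma$ lies in $\ker\chi$. So the corresponding closed geodesic in $S_p$ covers the one in $S$ with degree one. Thus $i(\gamma,g\mu_j)$ is at most the number of intersections of $R$, put in general position, with this closed geodesic in $S$. This number does not depend on $p$.
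\end{proof}

\begin{theorem}\label{closed}
Let $\Gamma$ be cocompact. The $t_\lambda$ with $\lambda\in\kl_n(\Gamma)$ form a basis of $\ka(\Gamma)$. The expansion of $t_\gamma$ involves only laminations $\lambda$ with $i(\lambda,\cdot)\leq i(\gamma,\cdot)$.
\end{theorem}
\begin{proof}
\textbf{Independence.} By Corollary \ref{presentation}, it suffices to treat an identity $\sum a_\lambda\lambda=\sum b_jr_j$ in $\kp(\Gamma)$, with integers $a_\lambda$, $b_j$ and relations $r_j$. Fix $\lambda_0\in\kl_n(\Gamma)$. For $x\in\kp(\Gamma_p)$, let $\phi(x)$ be the coefficient of $\widetilde\lambda_0$ in $\NF(x)$. This functional is invariant under the deck group and vanishes on $\ki(\Gamma_p)$.

The relation $r_j$ is given by a rose and some circles in $S$. Their preimage in $S_p$ has $p$ vertices. Each choice $\mathbf m=(m_1,\dots,m_p)$ of matchings at these vertices gives an element $\gamma_{\mathbf m}\in\kp(\Gamma_p)$. For fixed $m_2,\dots,m_p$, the sum over $m_1$ is a relation. So $\sum_{\mathbf m}\phi(\gamma_{\mathbf m})=0$.

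For large $p$, all these terms lie in $\IZ_{(p)}$ by Lemma \ref{integral}. The non-constant $\mathbf m$ form deck orbits of size $p$. Hence
$$\sum_m\phi(\gamma_{(m,\dots,m)})\equiv0\pmod p.$$
If $m$ contributes $(-2n)^e\beta$ to $r_j$, with $\beta$ a multicurve, then $\gamma_{(m,\dots,m)}=(-2n)^{ep}\widetilde\beta$. By Fermat's little theorem, the linear map $\beta\mapsto\phi(\widetilde\beta)$ sends every $r_j$ to zero modulo $p$. It sends $\sum a_\lambda\lambda$ to $a_{\lambda_0}$. So all large primes divide $a_{\lambda_0}$, and $a_{\lambda_0}=0$.

\textbf{Spanning.} Fix $\gamma$, and let $\Lambda$ be the finite set of $n$-laminations $\lambda$ with $i(\lambda,\cdot)\leq i(\gamma,\cdot)$. For large $p$, the expansion $\NF(\widetilde\gamma)$ has coefficients in $\IZ_{(p)}$, and they are constant on deck orbits. If $\widetilde\lambda$ occurs in it, then $\widetilde\lambda\leq\widetilde\gamma$. Summing over the lifts of a closed geodesic shows that $\lambda\in\Lambda$.

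Let $K$ be a field of characteristic $p$ and $\rho\in\Hom(\Gamma,\Sp_{2n}(K))$. By Lemmas \ref{pfaffian} and \ref{integral}, $\widetilde\gamma$ and $\NF(\widetilde\gamma)$ have the same value at the restriction of $\rho$ to $\Gamma_p$. The members of a deck orbit have equal values there, so the orbits of size $p$ contribute zero. Since $\tr(x^p)=(\tr x)^p$, a preimage $\widetilde\beta$ has the value $t_\beta(\rho)^p$. We obtain $t_\gamma(\rho)^p=\sum_{\lambda\in\Lambda}a_\lambda t_\lambda(\rho)^p$, with $a_\lambda\in\IF_p$ independent of $\rho$. Therefore
\begin{equation}\label{modp}
t_\gamma(\rho)=\sum_{\lambda\in\Lambda}a_\lambda t_\lambda(\rho).
\end{equation}

Suppose that over $\IC$ the function $t_\gamma$ is not in the span of the $t_\lambda$ with $\lambda\in\Lambda$. Then there are finitely many $\rho_i\in\Hom(\Gamma,G)$ and $z_i\in\IC$ with
$$\sum z_it_\gamma(\rho_i)=1,\qquad\sum z_it_\lambda(\rho_i)=0\quad(\lambda\in\Lambda).$$
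The $z_i$ and the matrix entries of the $\rho_i$ lie in a finitely generated subring of $\IC$. Such a ring has residue fields of every large characteristic. This contradicts \eqref{modp}.
\end{proof}

\subsection*{Results}
Theorems \ref{free} and \ref{closed}, together with Remark \ref{topological}, prove Theorem \ref{main}. They also show that the basis is adapted to all intersection numbers at once.

\begin{corollary}\label{filtration}
Let $c$ be a closed geodesic on $S$, not necessarily simple, and let $L\geq0$. The span of the $t_\gamma$ with $i(\gamma,c)\leq L$ has as a basis the $t_\lambda$ for the $n$-laminations $\lambda$ with $i(\lambda,c)\leq L$.
\end{corollary}

The last consequence concerns only curves. For $n=1$ it is the familiar growth rate $L^{6\mathsf g-6}$ of simple multicurves.

\begin{corollary}
Let $S$ be a closed hyperbolic surface of genus $\mathsf g$. For large $L$, the number of $n$-laminations of length at most $L$ lies between two positive constant multiples of $L^{(2\mathsf g-2)n(2n+1)}$.
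\end{corollary}
\begin{proof}
The exponent is the Krull dimension $e=(2\mathsf g-2)\dim G$ of $\ka(\pi_1S)$. Let $c$ be a filling curve. Hyperbolic length, word length and $i(\cdot,c)$ agree up to bounded factors. So we have to estimate the dimension of the space in Corollary \ref{filtration}. It contains all monomials of degree at most $c_1L$ in $e$ algebraically independent traces. The graded ring of symplectic invariants of $2\mathsf g$ matrices is finitely generated, so the space lies in the span of the monomials of degree at most $c_2L$ in finitely many generators of $\ka(\pi_1S)$. Here $c_1,c_2>0$ are constants. Both bounds grow like $L^e$.
\end{proof}

\end{document}
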